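# PCA from Second Moments: Sharp Thresholds and Exact Risk for Exponential Family and Dependent Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counts from photon-limited imaging and genomics are sparse, heteroskedastic and far from Gaussian. The precise theory of Principal Component Analysis (PCA) requires each observation to have a small effect on the sample covariance, and it can fail for such data.

We show that the accuracy predicted by this theory is attainable from second moments alone. Given i.i.d. symmetric random matrices, we estimate the spectral components of their mean above an explicit threshold, in polynomial time and with an exact asymptotic risk formula. The entries may be dependent, sparse or heavy-tailed. For exponential family data we attain the Gaussian phase transition, eigenvector accuracy and optimal shrinkage risk, even with a bounded number of photons per image. This risk is minimax over our class of distributions, and the threshold cannot be improved for Poisson data.

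## 1 Introduction

Many datasets consist of noisy measurements of vectors that vary in a few important directions. With $n$ samples in dimension $p$, we would like to know which directions can be estimated, and how well.

For Gaussian data with covariance $I+\ell vv^\top$ and $p/n\to\gamma$, the answer is classical (Baik, Ben Arous and Péché, 2005; Paul, 2007). The squared cosine between $v$ and the top sample eigenvector tends to

$$
c^2(\ell)=\frac{1-\gamma/\ell^2}{1+\gamma/\ell}\quad\text{if }\ell>\sqrt\gamma,\qquad c^2(\ell)=0\quad\text{otherwise.}\tag{1}
$$

Liu, Dobriban and Singer (2018) introduced $e$PCA for exponential family data. They *homogenize* the features, dividing each by the standard deviation of its noise. They then shrink and rescale eigenvalues under the conjecture that the Gaussian transition and formula (1) carry over.

We prove that the threshold $\sqrt\gamma$ and the accuracy (1) are attainable, down to a bounded total count per observation. At such low counts a new estimator is needed. Our result follows from a general theorem on random matrices, whose hypotheses involve only their mean and covariance.

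### 1.1 Photon-limited imaging

An X-ray free electron laser (XFEL) image may have far fewer photons than pixels. Suppose that the pixels are independent Poisson variables with mean $N/p$, where $N$ is fixed. There is no signal. Yet an image with $t$ photons has squared norm at least $t(p/N-2)$ after exact centering and homogenization. The largest $t$ among $n\asymp p$ images diverges, and so does the top eigenvalue of the homogenized sample covariance. The Gaussian theory therefore does not describe this matrix.

### 1.2 Dependent features

Genetic markers are correlated through linkage, and many other measurements share heavy-tailed random factors. Such data need not be a linear transform of independent variables. We treat them under fourth moment conditions, with a general covariance matrix.

### 1.3 Our contributions

1. We estimate the outlying spectral components of the mean of a random matrix and compute the asymptotic risk exactly (Thm. 3.1). We assume neither independent entries nor any moment beyond the second.

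2. For exponential family data we attain (1) and the optimal Gaussian shrinkage risk (Thm. 4.1). We also attain the optimal Gaussian risk for denoising by shrinkage (Thm. 5.1).

3. For dependent features with general covariance, we attain the eigenvector accuracy that PCA has on Gaussian data (Thm. 4.2).

4. We give matching lower bounds for the spiked model (Thm. 4.3).

The main tool is a bound on matrix moments in which a permutation pays a small factor *for each* break in its order (Sec. A.3). This controls products of length $\log p$ without losing a constant factor per step.

The results are theoretical. The running time is a polynomial whose degree grows near the threshold, and we report no experiments.

## 2 Related work

### 2.1 Heteroskedastic PCA

Donoho, Gavish and Johnstone (2018) derived optimal shrinkers for Gaussian covariance estimation. Dobriban, Leeb and Singer (2020) and Leeb and Romanov (2021) developed optimal prediction and shrinkage after whitening. Landa, Zhang and Kluger (2022) proved a Marchenko–Pastur law for rescaled counts. These exact results do not cover bounded total counts. Deleting the diagonal, as we do in Sec. 4, is a standard device (Florescu and Perkins, 2016; Zhang, Cai and Wu, 2022).

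### 2.2 Sharp matrix concentration

The most general sharp results use intrinsic freeness (Tropp, 2018; Bandeira, Boedihardjo and van Handel, 2023). Bandeira, Cipolloni, Schröder and van Handel (2026) obtain outlier transitions for Gaussian matrices with general covariance. Their extension to independent sums, through Brailovskaya and van Handel (2024), requires every summand to be much smaller than the total noise. We use their covariance parameter, with a worse power of $\log p$, and remove the restriction on the summands by changing the estimator.

### 2.3 Walks and distinct samples

Self-avoiding and non-backtracking walks reach the Kesten–Stigum threshold in sparse graphs (Massoulié, 2014; Bordenave, Lelarge and Massoulié, 2018). For low-rank models with independent entries, Stephan and Massoulié (2022), Bordenave, Coste and Nadakuditi (2023), and Stephan and Zhu (2024) obtain thresholds and overlaps at bounded degree. Bao et al. (2026) handle unknown variance profiles by random splitting, at a factor of two in the squared threshold.

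The closest method is that of Hopkins and Steurer (2017) and Ding, Hopkins and Steurer (2020). The latter use only second moments to recover a rank-one spike with positive correlation at the sharp threshold. They assume independent noise entries of unit variance, and do not obtain the optimal correlation. From these papers we take the idea of avoiding repeated observations and its implementation by color coding (Alon, Yuster and Zwick, 1995). Kong and Valiant (2017) use distinct samples to estimate spectral moments.

Bounding a tensor network by orienting its edges is an idea of Mingo and Speicher (2012), also used by Fan, Ma, Paquette and Wang (2026). Our additional step is to choose an orientation that gains many small factors at once.

## 3 Spectral estimation from second moments

### 3.1 The observation model

We observe i.i.d. real symmetric $p\times p$ matrices $W_1,\dots,W_n$ with finite second moments and mean $M$. Write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. The noise in their average is summarized by

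$$
\Phi(A)=\frac1n\,\mathbb E\,(W_1-M)A(W_1-M),\qquad
\nu^2=\frac1n\sup_{\|A\|_F=1}\operatorname{Var}\operatorname{tr}(AW_1).
$$

Split the mean into a bulk and spikes:

$$
M=M_0+\sum_i\lambda_iv_iv_i^\top,\qquad v_i\text{ orthonormal},\qquad M_0v_i=0.
$$

We make three assumptions, with fixed constants $a>0$ and $\kappa\ge1$.

- **(A1)** $\|M_0\|\le a-1/\kappa$ and $\sum_i|\lambda_i|\le\kappa$.
- **(A2)** Let $P=(aI-|M_0|)^{-1}$. There is a matrix $H$ commuting with $M_0$ such that $I\preceq H\preceq\kappa I$ and $\Phi(PHP)\preceq H$.
- **(A3)** $\nu\le\kappa(\log p)^{-30}$ and $n\ge(\log p)^2$.

The number $a$ is the threshold. When $M_0=0$, (A2) reads $\Phi(H)\preceq a^2H$, so $a^2$ plays the role of the Perron eigenvalue of $\Phi$. This is the Kesten–Stigum condition. Assumption (A3) says that the noise is spread over many directions. Typically $\nu\asymp p^{-1/2}$, and we have not optimized the exponent 30.

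Limits are taken as $p\to\infty$, uniformly over distributions satisfying the assumptions. Constants may depend on all fixed parameters and functions.

### 3.2 The estimator

Let $h$ be a fixed continuous function that vanishes on a neighborhood of $[-a,a]$. We approximate $h$ by a polynomial and estimate each power of $M$ without bias. Write $(K)_t=K(K-1)\cdots(K-t+1)$.

> **Algorithm 1: estimation of $h(M)$.**
>
> 1. Form the polynomial $f(z)=\sum_{t\le k}f_tz^t$ in (8), of degree at most $k\asymp\log p$.
> 2. Form $K\asymp\log p$ disjoint batches of equal size $n_0=(1-o(1))n/K$, with averages $\bar W_1,\dots,\bar W_K$. The value of $K$ is given in Sec. A.1.
> 3. Set $\Pi_\emptyset=I$ and $\Pi_S=\sum_{g\in S}\bar W_g\Pi_{S\setminus\{g\}}$ for $S\subseteq\{1,\dots,K\}$.
> 4. Return $\hat h=\sum_{t\le k}\frac{f_t}{(K)_t}\sum_{|S|=t}\Pi_S$.

The output is symmetric, and $\mathbb E\hat h=f(M)$. The cost after averaging is $O(2^KKp^3)$, which is polynomial in $p$. The algorithm uses only the data and $a,\kappa,h$.

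### 3.3 The exact risk

For $|\lambda_i|,|\lambda_j|>a$, define

$$
\Phi_{ij}(X)=\Phi\big((\lambda_i-M_0)^{-1}X(\lambda_j-M_0)^{-1}\big),\qquad
\Gamma_{ij}(B)=\sum_{s\ge0}v_i^\top\Phi_{ij}^s(B)v_j .
$$

The series converges geometrically. Our main result is proved in Sec. A.1.

**Theorem 3.1 (Exact risk from second moments).** *Under (A1)–(A3), $\|\mathbb E\hat h-h(M)\|_F\to0$. Moreover, uniformly over symmetric $B,B'$ of operator norm at most one,*

$$
\mathbb E\operatorname{tr}(B\hat hB'\hat h)=\sum_{i,j}h(\lambda_i)h(\lambda_j)\,\Gamma_{ij}(B)\,\Gamma_{ij}(B')+o(1).\tag{2}
$$

*The sum is over indices with $h(\lambda_i)h(\lambda_j)\ne0$.*

Taking $B=B'=I$ gives the Frobenius risk. Other choices give the accuracy of principal components.

**Corollary 3.2 (Principal components).** *Fix $\delta>0$. Suppose that $|\lambda_j|\ge a+\delta$, and that $\lambda_j$ is at distance at least $\delta$ from all other eigenvalues of $M$. A polynomial-time procedure returns a unit vector $\hat v_j$ with*

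$$
\mathbb E\langle\hat v_j,v_j\rangle^2\ge1/\Gamma_{jj}(I)-o(1).
$$

The procedure returns one vector for each point of a fixed grid of candidate eigenvalues, and $\hat v_j$ belongs to the point nearest $\lambda_j$. The data reveal which grid points are near an outlier (Sec. A.4). When $M_0=0$, we have $1/\Gamma_{jj}(I)\ge\kappa^{-1}(1-a^2/\lambda_j^2)$, so the correlation is positive all the way down to the threshold.

## 4 Homogenization and shrinkage

From now on $p/n\to\gamma\in(0,\infty)$, and we observe $n$ i.i.d. copies of a vector $Y$ with unknown mean.

### 4.1 Exponential family data

Given a latent vector $X$, let the coordinates of $Y$ be independent, with means $X(j)$ and variances $V(X(j))$. For Poisson data, $V(m)=m$. We use no other property of the family. For a known positive diagonal matrix $D$, put

$$
Z=D^{-1/2}(Y-\mathbb EY),\quad x=D^{-1/2}(X-\mathbb EX),\quad C=\operatorname{Cov}(x),\quad d_j=V(X(j))/D_{jj}.
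$$

Let $\ell_j,v_j$ be the eigenvalues and eigenvectors of $C$, and let $\bar d=p^{-1}\sum_jd_j$. For a constant $b$, assume:

- **(B1)** $d_j\le b$ almost surely for all $j$, and $\mathbb E\|x\|^4\le b$.
- **(B2)** $\max_j|\mathbb Ed_j-1|$, $\max_jC_{jj}$ and $\operatorname{Var}\bar d$ tend to zero.

**Theorem 4.1 (Covariance estimation).** *Assume (B1) and (B2). For every $\varepsilon>0$ there is a polynomial-time estimator with*

$$
\mathbb E\|\hat C-C\|_F^2\le\sum_j\ell_j^2\big(1-c^4(\ell_j)\big)+\varepsilon+o(1).\tag{3}
$$

*If $\ell_j$ exceeds $\sqrt\gamma$ and is separated from the other eigenvalues, both by a fixed margin, then Corollary 3.2 gives $\mathbb E\langle\hat v_j,v_j\rangle^2\ge c^2(\ell_j)-o(1)$.*

The sum in (3) is the risk of optimal shrinkage for Gaussian data (Donoho, Gavish and Johnstone, 2018).

No lower bound on the intensities is needed, and $C$ may have full rank. For example, let $Y$ be Poisson with mean $X=Nq$, where $N$ is fixed. Let $q$ be *any* random probability vector with $\mathbb Eq_j=1/p$ and $q_j\le\beta/p$. With $D=(N/p)I$, we have $d_j\le\beta$, $\bar d=1$, $\|x\|^2\le N\beta$ and $C_{jj}\le N\beta/p$. The theorem applies, although an image has only $N$ photons on average.

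For Poisson data with general mean $u$ and $D=\operatorname{diag}(u)$, we have $\operatorname{Var}\bar d\le\|C\|/(p\min_ju_j)$. If $n\min_ju_j/\log p\to\infty$, Bernstein's inequality shows that a vanishing fraction of the sample estimates $D$ accurately enough. At lower intensities we assume that $D$ is supplied, for instance from the radial symmetry of the mean XFEL image.

### 4.2 Dependent features

Now let $Z=Y-\mathbb EY$ have covariance $\Sigma$, with no conditional independence. Assume that for all unit vectors $u$ and symmetric $A$,

$$
\mathbb E(u^\top Z)^4\le b,\qquad \operatorname{Var}(Z^\top AZ)\le\frac{b\,p}{(\log p)^{60}}\|A\|_F^2.\tag{4}
$$

Let $\lambda_1,\dots,\lambda_r$ be the top eigenvalues of $\Sigma$, with $r$ fixed and eigenvectors $v_j$. Call the remaining eigenvalues $\sigma_i$, and set $\psi(\lambda)=\lambda+\frac\lambda n\sum_i\frac{\sigma_i}{\lambda-\sigma_i}$.

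**Theorem 4.2 (General covariance).** *Assume (4). Suppose that for fixed $a,\delta>0$, we have $\max_i\sigma_i\le a-\delta$ and $\psi'(a)\ge\delta$. If $\lambda_j\ge a+\delta$ is at distance at least $\delta$ from the other eigenvalues, then Corollary 3.2 gives*

$$
\mathbb E\langle\hat v_j,v_j\rangle^2\ge\frac{\lambda_j\psi'(\lambda_j)}{\psi(\lambda_j)}-o(1).
$$

*If $\Sigma=I+C$ with $C\succeq0$ and $\operatorname{tr}C\le b$, then (4) also implies (3).*

These are the threshold and squared cosine of ordinary PCA on Gaussian data with the same covariance (Bai and Yao, 2012; Dey and Lee, 2019).

### 4.3 Optimality

**Theorem 4.3 (Lower bounds).**

*(a) Fix $\ell_1>\dots>\ell_r>0$. Let $Y\sim\mathcal N(0,I+C)$, where $C=\sum_j\ell_jv_jv_j^\top$ has Haar-distributed eigenvectors. All estimators satisfy*

$$
\mathbb E\|\hat C-C\|_F^2\ge\sum_j\ell_j^2(1-c^4(\ell_j))-o(1),\qquad \mathbb E\langle\hat v,v_j\rangle^2\le c^2(\ell_j)+o(1).
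$$

*(b) Fix $0<\ell<\sqrt\gamma$ and arbitrary intensities $u_j\ge\ell/p$. Let $Y$ be Poisson with means $X(j)=u_j+\zeta\xi_j\sqrt{\ell u_j/p}$. Here $\xi$ is uniform on $\{\pm1\}^p$ and shared by all observations, while each observation has its own independent uniform sign $\zeta$. Every unit-vector estimator satisfies $\mathbb E\langle\hat v,\xi/\sqrt p\rangle^2=O(p^{-1/2})$.*

Both models satisfy (B1) and (B2) with prior probability tending to one. In (b), $C=\ell\xi\xi^\top/p$. Thus the sum in (3) is the asymptotic minimax risk over our class, for a given finite set of distinct spikes. The threshold is also sharp within the Poisson family. We do not claim that the risk is optimal for each individual noise distribution.

## 5 Denoising

Formula (2) also gives the risk of an empirical best linear predictor. In the model of Sec. 4.1, let $(x,Z)$ be a new observation, centered at the true mean. We predict $x$ by $\hat hZ$.

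**Theorem 5.1 (Denoising).** *Assume (B1) and (B2). For every $\varepsilon>0$ there is a choice of $h$ with*

$$
\mathbb E\|\hat hZ-x\|^2\le\sum_j\left(\ell_j-\frac{\ell_j^2c^4(\ell_j)}{1+\ell_jc^2(\ell_j)}\right)+\varepsilon+o(1).
$$

The sum is the optimal out-of-sample risk of spectral shrinkage in white noise (Dobriban, Leeb and Singer, 2020). A training observation can be denoised by leaving it out of Algorithm 1.

## A Appendix

### A.1 Proof of Theorem 3.1

Choose $\delta>0$ such that $h=0$ on $[-a(1+\delta),a(1+\delta)]$. Put $R=1+\delta/4$ and $\Lambda=\kappa+2a(1+\delta)$, so that $\|M\|<\Lambda$. We need two auxiliary results, proved in Secs. A.2 and A.3.

**Lemma A.1 (The polynomial).** *There is an explicit real polynomial $f$, of degree at most $k\asymp\log p$, such that:*

1. *$f\to h$ uniformly on $[-\Lambda,\Lambda]$;*
2. *$|f(z)|=O(p^{-2})$ for complex $|z|\le a(1+\delta/2)$;*
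3. *$|f(z)|=O(1)$ within distance $1/k$ of $[-\Lambda,\Lambda]$.*

Take $K=\lceil2kR/(R-1)\rceil$ and set $w_m=(n/n_0)^m/(K)_m$. Then $w_m\to1$ for each fixed $m$. Since $K/(K-k)\le2R/(R+1)<R$, for large $p$ we also have

$$
w_m\le R^m\qquad(m\le k).\tag{5}
$$

Let $E_g=\bar W_g-M$. A *word* of order $m$ is a random matrix

$$
[Q_0,\dots,Q_m]=\frac1{(K)_m}\sum_{g_1,\dots,g_m\text{ distinct}}Q_0E_{g_1}Q_1\cdots E_{g_m}Q_m,
$$

where the $Q_t$ are deterministic. Diagonalizing the covariance of $W_1$ gives

$$
n^{-1}\mathbb E\,(W_1-M)\otimes(W_1-M)=\sum_sA_s\otimes A_s.
$$

The $A_s$ are real symmetric and mutually orthogonal, with $\|A_s\|_F\le\nu$. In particular, $\Phi(X)=\sum_sA_sXA_s$.

Two products of the $E_g$ are uncorrelated unless they use the same batches. Hence words of different orders are uncorrelated. For words $\omega,\omega'$ of the same order $m$,

$$
\mathbb E\operatorname{tr}(\omega'^*B\omega B')=w_m\sum_{\pi\in S_m}\mathcal N_\pi,\tag{6}
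$$

where

$$
\mathcal N_\pi=\sum_{s_1,\dots,s_m}\operatorname{tr}\Big[(Q_0'A_{s_{\pi(1)}}\cdots A_{s_{\pi(m)}}Q_m')^*\,B\,(Q_0A_{s_1}\cdots A_{s_m}Q_m)\,B'\Big].
$$

This identity is the reason that only second moments matter.

Call $Q$ a *link* if $Q=q(M_0)$ for a complex function with $|q(\mu)|\le1/(a-|\mu|)$ on the spectrum of $M_0$. Call $Q$ a *cut* if $Q=v_iv_i^\top/a$ for some $i$.

**Proposition A.2 (Second moments of words).** *There is $\eta=O(k^{-14})$ with the following properties. Let $\omega,\omega'$ be words of order $m\le k$ made of links and cuts, with cuts at the sets of positions $J,J'$. Let $\|B\|,\|B'\|\le1$.*

1. *Every composition of maps $X\mapsto\Phi(Q'^*XQ)$, with $Q,Q'$ links, has norm $O(1)$ with respect to the operator norm, uniformly in its length.*
2. *If $J$ is empty, then $\mathbb E\|\omega\|_F^2=O(pw_m)$.*
3. *If $J,J'$ are nonempty, then*
$$
\sum_\pi\mathcal N_\pi=\mathbf 1\{J=J',\ |J|=1\}\,\mathcal N_{\rm id}+O\big(k^2\eta^{\max(1,|J|/2)}\big).
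$$
*When the indicator is one, $\mathcal N_{\rm id}=O(1)$.*

We now prove the theorem. At most $\kappa/a$ spikes exceed $a$ in modulus, and all other eigenvalues of $M$ lie in $[-a,a]$. Since $\mathbb E\hat h=f(M)$, the claim about the mean follows from Lemma A.1.

Choose $a'\in[aR,a(1+\delta/2)]$ at a distance bounded below from every $|\lambda_i|$. Let $\mathcal C$ be the boundary of the union of the disc $|z|\le a'$ and the $1/k$-neighborhood of $[-\Lambda,\Lambda]$. Its length is bounded, and $f=O(1)$ on it.

Substitute $\bar W_g=M+E_g$ in Algorithm 1. The estimate of $M^t$ becomes the sum of all words $[M^{t_0},\dots,M^{t_m}]$ with $t_0+\dots+t_m=t-m$. Expanding $G(z)=(z-M)^{-1}$ at infinity therefore gives

$$
\hat h=\sum_{m=0}^k\frac1{2\pi i}\oint_{\mathcal C}f(z)\,[\underbrace{G(z),\dots,G(z)}_{m+1}]\,dz.\tag{7}
$$

Write

$$
G(z)=G_0(z)+\sum_ic_i(z)v_iv_i^\top,\qquad G_0(z)=(z-M_0)^{-1},\qquad c_i(z)=\frac{\lambda_i}{z(z-\lambda_i)}.
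$$

For $|z|\ge aR$, the matrix $RG_0(z)$ is a link. By (A1), $\sum_i|c_i(z)|$ is $O(k)$ on $\mathcal C$ and $O(1)$ on $|z|=a'$. Expand (7) by the number of cuts, and measure errors in the norm $(\mathbb E\|\cdot\|_F^2)^{1/2}$.

*Two or more cuts.* There are at most $(k+1)^j$ ways to place $j$ cuts. By (5) and Proposition A.2, these terms have total norm

$$
O\Big(\sum_mR^{-m/2}\sum_{j\ge2}(O(k^2))^j\,k\,\eta^{j/4}\Big)=O(k^5\eta^{1/2})=o(1).
$$

*No cuts.* The integrand is analytic for $|z|>a$. Move the contour to $|z|=a'$, where $f=O(p^{-2})$. The total norm is $O(p^{-3/2})$.

*One cut.* Move the contour to the same circle. The integral over the circle has norm $O(p^{-2})$, and we collect a simple pole at each $\lambda_i$ outside it. Define

$$
\omega_i^{s,t}=[\underbrace{G_0(\lambda_i),\dots,G_0(\lambda_i)}_s,\ v_iv_i^\top,\ \underbrace{G_0(\lambda_i),\dots,G_0(\lambda_i)}_t].
$$

Its norm is $O(R^{-(s+t)/2})$, which is summable. We may thus replace $f(\lambda_i)$ by $h(\lambda_i)$ in the residues. Up to an error of norm $o(1)$,

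$$
\hat h=\sum_ih(\lambda_i)\sum_{s+t\le k}\omega_i^{s,t}.
$$

For $s+t=s'+t'=m$, Proposition A.2 gives

$$
\mathbb E\operatorname{tr}\big((\omega_j^{s',t'})^\top B\,\omega_i^{s,t}B'\big)
=w_m\Big[\mathbf 1_{s=s'}\big(v_i^\top\Phi_{ij}^s(B)v_j\big)\big(v_i^\top\Phi_{ij}^t(B')v_j\big)+O(R^{-2m}k^2\eta)\Big].
$$

The main term in brackets is $O(R^{-2m})$. Summing, and using (5) and $w_m\to1$, proves (2). ∎

### A.2 Proof of Lemma A.1

Fix an odd integer $\alpha$ with $((1+\delta/2)/(1+\delta))^\alpha\le1/3$. Put $\theta=(a(1+\delta)/\Lambda)^\alpha$, $k_0=\lceil12\theta^{-2}\log p\rceil$ and $k=\alpha k_0$. With $y=(z/\Lambda)^\alpha$, define the Bernstein polynomial

$$
f(z)=\sum_{j=0}^{k_0}h\Big(\Lambda\big(\tfrac{2j}{k_0}-1\big)^{1/\alpha}\Big)\binom{k_0}j\Big(\frac{1+y}2\Big)^j\Big(\frac{1-y}2\Big)^{k_0-j}.\tag{8}
$$

Part 1 is Bernstein's approximation theorem. Let $\rho=(|1+y|+|1-y|)/2$, so that $|f(z)|=O(\rho^{k_0})$. Within distance $1/k$ of the interval, $\rho\le1+O(1/k)$. This proves part 3.

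In the disc of part 2, $|y|\le\theta/3$ and $1\le\rho\le\sqrt{1+|y|^2}$. The number $q=|1+y|/(2\rho)$ satisfies $|2q-1|\le|y|$. Only terms with $|2j/k_0-1|>\theta$ contribute to (8). Hoeffding's inequality for $\mathrm{Binomial}(k_0,q)$ gives

$$
|f(z)|=O\big(e^{k_0\theta^2/18}\,e^{-2k_0\theta^2/9}\big)=O(p^{-2}).\qquad∎
$$

### A.3 Proof of Proposition A.2

#### A.3.1 Normalization

Replace $A_s$ by $P^{1/2}A_sP^{1/2}$, and do the same to $B$ and $B'$. Replace each link or cut $Q$ by $P^{-1/2}QP^{-1/2}$, and replace $H$ by $aPH$. The values $\mathcal N_\pi$ are unchanged. After diagonalizing the new covariance and changing constants, we may assume that:

- $I\preceq H\preceq\kappa I$ and $\Phi(H)\preceq H$;
- links have norm at most one and commute with $H$;
- cuts have rank one and norm at most one.

Below we allow any cuts of this form, and any complex $B,B'$. Put

$$
\tau=\nu\sqrt\kappa,\qquad\eta=(2k)^{16}\tau=O(k^{-14}).
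$$

Consider the norm $\|X\|_H=\|H^{-1/2}XH^{-1/2}\|$. Multiplication by a link is a contraction in this norm. So is $\Phi$, because a completely positive map attains its norm at the identity. Since $\|X\|_H\le\|X\|\le\kappa\|X\|_H$, every composition in part 1 has norm at most $\kappa$. This proves part 1.

Let $T=\sum_sA_s\otimes A_s$, a tensor with four indices, or *legs*. Any split of its legs into inputs and outputs defines a linear map.

**Lemma A.3.** *For large $p$, a split into two and two has norm at most one. A split into one and three has norm at most $\tau$. If a leg is contracted with a vector of norm at most one, the remaining tensor has Euclidean norm at most $\tau$.*

*Proof.* One split into two and two is the covariance operator, of norm at most $\nu^2\le1$. The other two are $\Phi$, acting with the Frobenius norm. This action is self-adjoint, and its spectral radius is at most one because its powers are bounded.

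For a split into one and three, the Gram matrix on the single leg is

$$
\sum_s\|A_s\|_F^2A_s^2\preceq\nu^2\Phi(I)\preceq\tau^2I.
$$

This proves the last two claims. ∎

#### A.3.2 Networks without tadpoles

We view $\mathcal N_\pi$ as a network with a copy of $T$ at each vertex $1,\dots,m$. The trace defines a circuit that visits $1,\dots,m$ and then $\pi(m),\dots,\pi(1)$. A matrix lies between each pair of consecutive visits. At the two ends these matrices are $Q_0'^*BQ_0$ and $Q_mB'Q_m'^*$.

If such a matrix involves a cut, it has rank at most one. We factor it into two vectors, which *cap* the adjacent legs. Otherwise it defines an edge. A vertex with a capped leg is *anchored*.

A *left tadpole* of length $x\ge1$ occurs if $\pi(x)=x$, the set $\{1,\dots,x\}$ is preserved by $\pi$, and neither word has a cut at positions $0,\dots,x-1$. Right tadpoles are defined by reversing both words.

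**Lemma A.4.** *If $1\le m\le k$ and $J\neq\emptyset$, then*

$$
\sum_{\pi\text{ without tadpoles}}|\mathcal N_\pi|\le2\eta^{\max(1,|J|/2)}\|B\|\|B'\|.
$$

*Proof.* Assume that $\|B\|=\|B'\|=1$, and fix $\pi$ without tadpoles. The graph has no loops, since a loop would be a tadpole of length one. Call an ordering of the vertices *admissible* if every unanchored vertex has both an earlier and a later neighbor.

*Step 1: an admissible ordering exists.* We use the ear construction of Lempel, Even and Cederbaum (1967). Start with the anchored vertices in any order. Let $U$ be a connected component of the vertices not yet ordered.

If $U$ has two distinct ordered neighbors, join them by a path through $U$. Insert the interior of this path, in path order, immediately after the earlier of the two. Each inserted vertex then has an earlier and a later neighbor.

Otherwise $U$ has just one ordered neighbor $z$. No vertex of $U$ is anchored, so every run of visits to $U$ is preceded and followed by a visit to $z$. The two visits to $z$ divide the circuit into a left arc and a right arc. The visits to $U$ must fill one or both arcs, and a filled arc contains no cut. They cannot fill both, since $J\ne\emptyset$. If they fill one, then $U\cup\{z\}$ is a tadpole. This contradiction shows that the construction continues until all vertices are ordered.

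*Step 2: the bound from an ordering.* Direct each edge from its earlier to its later endpoint. Call a vertex *light* if it is anchored, or has one or three incoming edges.

Contract the network in the given order. Each vertex applies a linear map, tensored with an identity, to the tensor carried by the currently open edges. Edge matrices have norm at most one. By Lemma A.3,

$$
|\mathcal N_\pi|\le\tau^L,
$$

where $L$ is the number of light vertices. Choose an admissible ordering that maximizes $L$. Every cut in the first word anchors a vertex, and a vertex is adjacent to at most two such cuts. Thus $L\ge\max(1,|J|/2)$.

*Step 3: breaks force light vertices.* Call an edge *single* if no other edge has the same endpoints. We claim that each endpoint of a single edge is light or adjacent to a light vertex.

Let $x$ be such an endpoint, and suppose it is not light. It has two incoming and two outgoing edges. By symmetry, assume that the single edge is outgoing. Then the two outgoing edges lead to distinct vertices. Let $y$ be the earlier one, and move $x$ to just after $y$.

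This reverses only the edge $xy$, and $x$ now has three incoming edges. If $y$ was not light, it now has one incoming edge. The new ordering would be admissible and have more light vertices, which is impossible. This proves the claim. Consequently, at most $5L$ vertices are light or endpoints of single edges.

A *break* of $\pi$ is an index $i<m$ with $|\pi(i+1)-\pi(i)|\ne1$. At a break, either $\pi(i)$ is anchored, or it is joined to $\pi(i+1)$ by an edge. That edge is single unless it is parallel to one of the two end edges. Hence $\pi$ has at most $5L+2\le7L$ breaks.

*Step 4: counting.* A permutation with $\beta$ breaks is determined by their positions, and by the first value and direction of each of its $\beta+1$ runs. There are at most $(2k)^{2\beta+1}$ such permutations. So at most $(2k)^{14L+2}\le(2k)^{16L}$ permutations have a given value of $L$. Summing $(2k)^{16L}\tau^L=\eta^L$ proves the lemma, since $\eta\le1/2$ for large $p$. ∎

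#### A.3.3 Summing the tadpoles

Suppose that both words have links at positions $0,\dots,x-1$. Define

$$
\mathcal K_x(B)=\sum_{\pi\in S_x}\sum_{s_1,\dots,s_x}(Q_0'A_{s_{\pi(1)}}\cdots Q_{x-1}'A_{s_{\pi(x)}})^*B\,(Q_0A_{s_1}\cdots Q_{x-1}A_{s_x}).
$$

Let $\mathcal L_x$ be the same sum restricted to $\pi(x)=x$, and let $\mathcal K_0=\mathcal L_0$ be the identity map. Put $\Phi_x(X)=\Phi(Q_{x-1}'^*XQ_{x-1})$ and $\Psi_x=\Phi_x\circ\dots\circ\Phi_1$. Thus $\Psi_x$ is the term of the identity permutation.

Classifying $\pi$ by its longest left tadpole gives

$$
\mathcal L_x=\Phi_x\circ\mathcal K_{x-1},\qquad\mathcal K_x=\mathcal L_x+\sum_{t=0}^{x-1}\Theta_{t,x}\circ\mathcal L_t.
$$

Here $\Theta_{t,x}$ sums over permutations of $\{t+1,\dots,x\}$ with no left tadpole. For unit vectors $u,u'$, the number $u'^*\Theta_{t,x}(X)u$ is a sum of networks with cuts at the last position. These have no right tadpole either, so Lemma A.4 gives $\|\Theta_{t,x}\|\le2\eta$.

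Suppose inductively that $\|\mathcal K_t\|\le2\kappa$ for $t<x$. Then $\|\mathcal L_t\|\le2\kappa^2$ for $t\le x$. Unrolling the recursion and using part 1 gives

$$
\|\mathcal K_x-\Psi_x\|\le4\kappa^3k^2\eta\le\kappa,
$$

which closes the induction. It follows that $\|\mathcal L_x-\Psi_x\|=O(k^2\eta)$. The same bounds hold from the right. Part 2 follows from (6) and the bound on $\mathcal K_m$, since the trace costs a factor of at most $p$.

For part 3, remove the longest left and right tadpoles, of lengths $x,y\ge0$. They are disjoint because $J\ne\emptyset$. The remaining network has the same cuts and no tadpoles. Conversely, attaching arbitrary tadpoles of these lengths to such a network recovers each permutation exactly once.

Summing over the two tadpoles replaces $B$ by $\mathcal L_x(B)$, and $B'$ by its analogue from the right. Both have bounded norm. There are at most $(k+1)^2$ pairs $(x,y)$. By Lemma A.4, the terms with $x+y<m$ total $O(k^2\eta^{\max(1,|J|/2)})$.

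The case $x+y=m$ occurs only when $J=J'=\{x\}$. Replacing $\mathcal L$ by $\Psi$ on both sides then gives $\mathcal N_{\rm id}$, with error $O(k^2\eta)$. This term is bounded, because it is the trace of a rank-one matrix of bounded norm. ∎

### A.4 Proof of Corollary 3.2

Take $h(\lambda)=1$ for $|\lambda|\ge a+\delta$ and $h(\lambda)=0$ for $|\lambda|\le a+\delta/2$. By Cauchy–Schwarz and the definition of $\nu$,

$$
\|\Phi(uu'^\top)\|\le\nu^2\|u\|\|u'\|.\tag{9}
$$

Hence $\Gamma_{ii'}(v_jv_j^\top)=\mathbf 1_{i=i'=j}+O(\nu^2)$. For $y=\hat hv_j$, Theorem 3.1 now gives

$$
\langle y,v_j\rangle\to1\text{ in }L^2,\qquad\mathbb E\|y\|^2=\Gamma_{jj}(I)+o(1),\qquad\mathbb E\|\hat h\|_F^2=O(1).
$$

It remains to extract the direction of $y$. Let $g$ be a tent function of height one and half-width $\delta/4$, centered at a point of a grid with spacing $\delta/8$. For the point nearest $\lambda_j$, we have $g(M)=g(\lambda_j)v_jv_j^\top$ and $g(\lambda_j)\ge1/2$.

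Put $k_1=\lfloor(\log\log p)^{1/2}\rfloor$. Before computing $\hat h$, reserve $k_1$ batches of size $\lfloor n/k_1^2\rfloor$, with averages $W_1',\dots,W_{k_1}'$. This uses a vanishing fraction of the data. Let $g_1$ be the Bernstein polynomial of $g$ on $[-\Lambda,\Lambda]$ of degree $k_1$. Its coefficients are at most $e^{O(k_1)}$. Form $\hat g$ by replacing each power $M^t$ in $g_1(M)$ by $W_1'\cdots W_t'$, and symmetrizing.

Assumption (A2) implies $\|\Phi(I)\|=O(1)$. So for unit vectors $u,u'$,

$$
\mathbb E\|W_t'u\|^2=O(k_1^2),\qquad\mathbb E\big(u^\top(W_t'-M)u'\big)^2=O(k_1^2\nu^2).
$$

Telescoping the products and using independence gives

$$
\mathbb E\big(u^\top(\hat g-g_1(M))u'\big)^2\le\nu^2k_1^{O(k_1)}=o(1).
$$

Apply this to the columns of $\hat h$, which is independent of $\hat g$. Since $g_1\to g$ uniformly,

$$
\|\hat h\hat g\hat h-\hat hg(M)\hat h\|_F\to0\quad\text{in probability.}
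$$

Thus $\|\hat h\hat g\hat h\|_F$ tends to zero for tents containing no eigenvalue. For the tent nearest $\lambda_j$, the matrix approximates $g(\lambda_j)yy^\top$, whose norm is at least $1/2-o_P(1)$. This identifies the occupied grid points.

Let $\hat v_j$ be the top eigenvector for that tent. Then $\langle\hat v_j,v_j\rangle^2=1/\max(1,\|y\|^2)+o_P(1)$. Moreover, $\mathbb E\max(1,\|y\|^2)=\Gamma_{jj}(I)+o(1)$, because $\|y\|\ge1-o_P(1)$. Jensen's inequality completes the proof. ∎

### A.5 Proofs of Theorems 4.1, 4.2 and 5.1

#### A.5.1 Removing the unknown mean

Divide the observations into groups of size $n_1=\lfloor\sqrt n\rfloor$. The unbiased sample covariance of $Z$ within a group does not depend on $\mathbb EY$. It equals

$$
\frac1{n_1}\sum_iZ_iZ_i^\top-S',\qquad S'=\frac1{n_1(n_1-1)}\sum_{i\ne i'}Z_iZ_{i'}^\top.
$$

The entries of the two terms are uncorrelated, and $\operatorname{Var}\operatorname{tr}(AS')=O(n_1^{-2})\|A\|_F^2$. We apply Theorem 3.1 to these i.i.d. group matrices, possibly after deleting the diagonal or subtracting $I$.

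The term $S'$ contributes $O(1/(nn_1))$ to $\nu^2$. By (9), it contributes $O(p/(nn_1))=o(1)$ to the norm of $\Phi$. Up to these errors and a factor $1+o(1)$, we may therefore compute $\nu$ and $\Phi$ from the single-observation matrix $ZZ^\top$, modified in the same way.

#### A.5.2 Exponential family data

Let $W$ be $ZZ^\top$ with its diagonal deleted. Its mean is $M=C-\operatorname{diag}(C)$. The nuclear norm of $M$ is at most $2\operatorname{tr}C=O(1)$, and

$$
\|M-C\|_F^2\le\max_jC_{jj}\cdot\operatorname{tr}C\to0.
$$

We take $M_0=0$.

Write $Z=x+e$. For symmetric $A$ with zero diagonal, conditional independence and (B1) give

$$
\mathbb E(Z^\top AZ)^2=\mathbb E(x^\top Ax)^2+4\,\mathbb E\sum_j(Ax)_j^2d_j+2\sum_{j,l}A_{jl}^2\,\mathbb Ed_jd_l=O(\|A\|_F^2).
$$

Thus $\nu^2=O(1/n)$.

Put $q_j=x_j^2+d_j$. Given $X$, the expected $(i,l)$ entry of $W^2$ is $x_ix_l\sum_{j\ne i,l}q_j$ for $i\ne l$. For $i=l$ it is $q_i\sum_{j\ne i}q_j$. Therefore, in operator norm,

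$$
\mathbb E[W^2\mid X]=p\bar d\,\big(xx^\top+\operatorname{diag}(d)\big)+O\big((b+\|x\|^2)^2\big).
$$

Let $H=I+C$. By (B2) and Cauchy–Schwarz, $\Phi(I)=\gamma H+o(1)$. By (9), $\Phi(C)=o(1)$. Hence $\Phi(H)=\gamma H+o(1)$, and (A1)–(A3) hold for every fixed $a>\sqrt\gamma$.

For each fixed $s\ge1$, we obtain $\Phi^s(I)=\gamma^sH+o(1)$. Summing the geometric series in the eigenbasis of $M$ gives, for the positive spikes above $a$,

$$
\Gamma_{ij}(I)=\frac{\mathbf 1_{i=j}}{c^2(\lambda_i)}+o(1),\qquad
\Gamma_{ij}(H)=\mathbf 1_{i=j}\Big(\frac1{c^2(\lambda_i)}+\lambda_i\Big)+o(1).\tag{10}
$$

The eigenvector claim follows from Corollary 3.2 and the Davis–Kahan theorem, since $\|M-C\|\to0$. Theorem 3.1 also gives

$$
\mathbb E\|\hat h-C\|_F^2=\|C\|_F^2-\sum_i\Big(2\lambda_ih(\lambda_i)-\frac{h(\lambda_i)^2}{c^4(\lambda_i)}\Big)+o(1).
$$

Choose $h(\lambda)=\lambda c^4(\lambda)\chi(\lambda)$. Here $\chi$ increases continuously from zero at $\sqrt\gamma+\delta$ to one at $\sqrt\gamma+2\delta$, and $a=\sqrt\gamma+\delta/2$. Only boundedly many eigenvalues exceed $\sqrt\gamma$, and $c(\lambda)\to0$ at the threshold. The cutoff therefore costs at most $\varepsilon$ for small $\delta$. Weyl's inequality lets us replace $\lambda_i$ by $\ell_i$. This proves Theorem 4.1.

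For a new observation, $\mathbb EZZ^\top=H+o(1)$ and $\mathbb EZx^\top=C$. By (2) and (10),

$$
\mathbb E\|\hat hZ-x\|^2=\operatorname{tr}C-\sum_i\Big(2\lambda_ih(\lambda_i)-h(\lambda_i)^2\,\frac{1+\lambda_ic^2(\lambda_i)}{c^4(\lambda_i)}\Big)+o(1).
$$

Taking $h(\lambda)=\chi(\lambda)\lambda c^4(\lambda)/(1+\lambda c^2(\lambda))$ proves Theorem 5.1. ∎

#### A.5.3 Dependent features

Take $W=ZZ^\top$. Condition (4) gives (A3). For symmetric $A$,

$$
\mathbb E(W-\Sigma)A(W-\Sigma)=\operatorname{tr}(A\Sigma)\Sigma+\operatorname{Cov}(Z^\top AZ,ZZ^\top)-\Sigma A\Sigma.
$$

Test the covariance term against a unit vector. By (4) and Cauchy–Schwarz, its norm is $o(p)\|A\|$. Thus

$$
\Phi(A)=n^{-1}\operatorname{tr}(A\Sigma)\Sigma+o(\|A\|).\tag{11}
$$

Let $M_0$ be $\Sigma$ with its top $r$ components removed. We have

$$
n^{-1}\operatorname{tr}(P^2\Sigma^2)=1-\psi'(a)+o(1)\le1-\delta+o(1).
$$

So (A2) holds with $H=I+t\Sigma$, for a sufficiently large constant $t$.

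Put $\alpha=n^{-1}\sum_i\sigma_i/(\lambda_j-\sigma_i)^2$ and $\beta=n^{-1}\sum_i\sigma_i^2/(\lambda_j-\sigma_i)^2$. By (11), $\Phi_{jj}^s(I)=\alpha\beta^{s-1}\Sigma+o(1)$ for each fixed $s\ge1$. Since $\psi'(\lambda_j)=1-\beta$ and $\psi(\lambda_j)/\lambda_j=1-\beta+\lambda_j\alpha$,

$$
\Gamma_{jj}(I)=1+\frac{\lambda_j\alpha}{1-\beta}+o(1)=\frac{\psi(\lambda_j)}{\lambda_j\psi'(\lambda_j)}+o(1).
$$

Corollary 3.2 proves the first claim of Theorem 4.2. If $\Sigma=I+C$, take instead $W=ZZ^\top-I$ and $M_0=0$. Then (11) gives $\Phi(I)=\gamma(I+C)+o(1)$, and the argument of Sec. A.5.2 proves (3). ∎

### A.6 Proof of Theorem 4.3

*Part (a).* Let $S=n^{-1}\sum_iY_iY_i^\top$, with spectral projections $\Pi_\mu$. Let $A$ be $C$ or $v_jv_j^\top$. The posterior mean $\hat A$ is an orthogonally equivariant function of $S$, so it is scalar on each eigenspace of $S$. Since $\mathbb E\|\hat A\|_F^2=\mathbb E\operatorname{tr}(\hat AA)$, orthogonal projection gives

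$$
\mathbb E\|\hat A\|_F^2\le\mathbb E\sum_\mu\frac{(\operatorname{tr}\Pi_\mu A)^2}{\operatorname{rank}\Pi_\mu}.\tag{12}
$$

Condition on the eigenvectors of $C$. The data along $v_j$ are independent of the other coordinates. The Schur complement formula and the Marchenko–Pastur law give, in probability for $\operatorname{Im}z>0$,

$$
v_j^\top(S-z)^{-1}v_j\to-\frac1{z\big(1+(1+\ell_j)m(z)\big)}.
$$

Here $m$ is the companion Stieltjes transform, which satisfies $z=-1/m+\gamma/(1+m)$ (Bai and Silverstein, 2010).

A positive atom of the limiting measure requires $m=-1/(1+\ell_j)$. A residue calculation shows that there is one exactly when $\ell_j>\sqrt\gamma$. It lies at $(1+\ell_j)(1+\gamma/\ell_j)$ and has mass $c^2(\ell_j)$. These locations are distinct for distinct supercritical spikes.

An atom at zero occurs only if $\gamma>1$. In that case the null space has diverging dimension and contributes $o(1)$ to (12). The nonzero eigenvalues of $S$ then stay away from zero with probability tending to one.

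The sum of the squared atoms of a measure is upper semicontinuous under weak convergence. So (12) is at most $\sum_j\ell_j^2c^4(\ell_j)+o(1)$ for $A=C$, and at most $c^4(\ell_j)+o(1)$ for $A=v_jv_j^\top$. The Bayes risk is $\|A\|_F^2-\mathbb E\|\hat A\|_F^2$, which proves the first bound. The second follows from $\mathbb E\langle\hat v,v_j\rangle^2\le(\mathbb E\|\hat A\|_F^2)^{1/2}$.

*Part (b).* We use the second moment method, as in Banks et al. (2018). Let $L_\xi$ be the likelihood ratio of the sample against independent Poisson variables with means $u_j$. Write $\mathbb E_0$ for expectation under that null law.

For one Poisson variable with null mean $u$, the likelihood ratios at means $t,t'$ have inner product $\exp((t-u)(t'-u)/u)$. Let $\xi'$ be an independent copy of $\xi$, and put $Q=\langle\xi,\xi'\rangle/\sqrt p$. Averaging over the signs $\zeta$ gives

$$
\mathbb E_0L_\xi L_{\xi'}=\cosh^n(\ell Q/\sqrt p)\le e^{\rho Q^2/2},\qquad\rho=\ell^2n/p.
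$$

Since $\|\hat v\hat v^\top\|_F=1$, Cauchy–Schwarz yields

$$
\big(\mathbb E\langle\hat v,\xi/\sqrt p\rangle^2\big)^2
\le\mathbb E_0\Big\|\mathbb E_\xi\big[L_\xi\,\xi\xi^\top/p\big]\Big\|_F^2
\le\frac1p\,\mathbb E\big[Q^2e^{\rho Q^2/2}\big]\le\frac{(1-\rho)^{-3/2}}p.
$$

The last step uses that the even moments of $Q$ are at most those of a standard Gaussian. As $\rho\to\ell^2/\gamma<1$, the claim follows. ∎
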